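\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Gaussian fluctuations in random greedy hypergraph matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $r\ge3$ and run the random greedy matching algorithm to termination on an $r$-uniform, $D$-regular hypergraph with $N$ vertices. Under a codegree condition and a stability condition, we prove that the number of unsaturated vertices is asymptotically normal, with variance asymptotic to $\frac r{2r-1}N((r-1)D)^{-1/(r-1)}$. We also determine the limiting covariances of linear statistics of the unsaturated set. Both conditions hold for random greedy packing of partial Steiner systems with any fixed parameters. In particular, the number of edges left by the triangle removal process is asymptotically normal with variance $(1+o(1))\frac{3}{10\sqrt2}n^{3/2}$.
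\end{abstract}

\section{Introduction}

Fix $r\ge3$, and let $\mc H$ be an $r$-uniform, $D$-regular hypergraph on a set $V$ of $N$ vertices, with $D\to\infty$. The random greedy matching algorithm repeatedly selects a uniformly random edge among those disjoint from all earlier selections, until there is none. Let $Y$ be the number of vertices that it leaves unsaturated. We are interested in the distribution of $Y$.

The principal example is random greedy packing. For fixed $1<\ell<k$, the vertices of $\mc H_{\ell,k}$ are the $\ell$-subsets of $[n]$, and each $k$-subset of $[n]$ gives the edge formed by its $\ell$-subsets. Thus $r=\binom k\ell$, $D=\binom{n-\ell}{k-\ell}$, and matchings are partial Steiner systems. On $\mc H_{2,3}$ the algorithm is the triangle removal process of Bollob\'as and Erd\H os.

A heuristic suggests the answer. Let $P$ be the matrix with zero diagonal whose $(u,v)$ entry is the degree of the pair $\{u,v\}$ divided by $D$. Choose the time scale so that a proportion $p=e^{-t}$ of the vertices is unsaturated at time $t$. The process should end at about
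\[ p_*=((r-1)D)^{-1/(r-1)}. \]
Let $w$ be an eigenvector of $P$ with eigenvalue $\lambda$, and sum $w$ over the unsaturated vertices. To first order, a deviation in this sum decays at rate $1+\lambda$, while the random choices add variance at rate $(1+\lambda)p\|w\|_2^2$. These effects balance at variance $\frac{1+\lambda}{1+2\lambda}p\|w\|_2^2$. The constant vector has $\lambda=r-1$.

Our main result, Theorem~\ref{thm:main}, shows that this prediction is correct at termination. For packing it gives the following.

\begin{theorem}\label{thm:pack}
Fix $1<\ell<k$ and let $\mc H=\mc H_{\ell,k}$. As $n\to\infty$,
\[ \Var Y=(1+o(1))\frac r{2r-1}Np_*,\qquad \frac{Y-\E Y}{\sqrt{\Var Y}}\Rightarrow\mc N(0,1). \]
In the final graph of the triangle removal process, the number of edges and the degree of a given vertex are each asymptotically normal, with variances asymptotic to $\frac3{10\sqrt2}n^{3/2}$ and $\frac23\sqrt{n/2}$ respectively.
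\end{theorem}

Earlier work concerns the typical size of $Y$. Spencer \cite{Sp} and R\"odl and Thoma \cite{RT} showed that $Y=o(N)$ with high probability when pairs have degree $o(D)$. Bennett and Bohman \cite{BB} obtained a polynomial saving. They also identified a barrier: to follow the process further, one apparently has to show that early variations in the degrees die out. Bohman, Frieze and Lubetzky \cite{BFL} found the exponent of $Y$ for $\mc H_{2,3}$, and Joos and K\"uhn \cite{JK} found it for all $\mc H_{\ell,k}$. Recently it was shown that $Y/(Np_*)\to1$ in $L^2$, for triangles in \cite{OAI} and by Keevash \cite{Ke} for a class that includes all $\mc H_{\ell,k}$.

For triangles these last theorems give $\Var Y=o(n^3)$. As far as we know, neither the order of the variance nor a limit law was known for any $\mc H_{\ell,k}$. Central limit theorems are available in settings of bounded degree or bounded average degree \cite{DFP,PS}, where a single choice has only a local effect. Here one early choice is expected to change the fate of polynomially many vertices. We must show that these changes cancel, so that the variance is created at the very end of the process.

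Section~\ref{sec:state} states the general theorem and derives Theorem~\ref{thm:pack}. Section~\ref{sec:proof} contains the proof. From \cite{OAI,Ke} we take the plan of freezing the process when the degree is $D^\eps$, analysing the remainder by backward queries on a tree, and using stability to solve the tree equations. The main new ingredient is an energy inequality for the discrete derivatives of the expected outcome. It is in the spirit of the Bochner identities of Bakry and \'Emery \cite{BE} and their discrete versions \cite{BCDP}.

\section{Gaussian Fluctuations}\label{sec:state}

Let $\Delta_j$ be the maximum degree of a $j$-set in $\mc H$. We write $\|\cdot\|_b$ for the $\ell^b$ norm of a vector and for the corresponding operator norm. Fix $c\in(0,1/r)$. We assume that $N\le D^{1/c}$, and that
\begin{gather}
\Delta_{r-1}=1,\qquad \Delta_j\le D^{\frac{r-j}{r-1}-c}\quad(2\le j\le r-1),\label{eq:codeg}\\
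\|e^{-sP}\|_\infty\le(\log D)^{1/c}\quad(0\le s\le\log D).\label{eq:stable}
\end{gather}
Condition \eqref{eq:stable} is a version of the stability hypothesis in \cite{Ke}. It implies that every eigenvalue of $P$ is at least $-o(1)$. For $w\in[-1,1]^V$, let $Y_w$ be the sum of $w$ over the vertices that are unsaturated at termination, and put
\[ \mu=p_*\|w\|_1,\qquad \sigma^2=p_*\big\langle w,(I+P)(I+2P)^{-1}w\big\rangle. \]

\begin{theorem}\label{thm:main}
There is $\kappa=\kappa(r,c)>0$ with the following property. If $\|w\|_2^2\ge c\|w\|_1$ and $\mu\ge D^c$, then $\Var Y_w=(1+O(D^{-\kappa}))\sigma^2$ and
\[ \sup_{a\in\mathbb R}\big|\Pr(Y_w-\E Y_w\le a\sigma)-\Pr(\mc N(0,1)\le a)\big|=O(D^{-\kappa}). \]
\end{theorem}

Note that $\sigma^2=\Theta(\mu)$. Since $N\ge D/\Delta_2$, the choice $w\equiv1$ is always allowed, after decreasing $c$. The centering is at the true mean, which we do not compute to within $\sigma$.

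\begin{proof}[Proof of Theorem~\ref{thm:pack}]
Two $k$-sets share at most $\binom{k-1}\ell\le r-2$ subsets of size $\ell$, so $\Delta_{r-1}=1$. A family of $j$ subsets of size $\ell$ that spans $m$ points, $\ell<m<k$, has degree $O(n^{k-m})$. Here $j\le\binom m\ell$, so $\frac{j-1}{r-1}<\frac{m-\ell}{k-\ell}$ by strict convexity. This gives \eqref{eq:codeg}.

For $J\subsetneq[\ell]$ let $M_J$ be the Markov operator on $[n]^\ell$ that resamples the coordinates outside $J$. These operators commute and are idempotent, so $\|e^{-sM_J}\|_\infty\le2$. Thus $M=\sum_J\binom{k-\ell}{\ell-|J|}M_J$ satisfies $\|e^{-sM}\|_\infty=O(1)$ for $s\ge0$. Now modify $M_J$ so that, from a tuple with distinct entries, it draws distinct unused points. This changes $M$ by $O(1/n)$ in norm, and on such tuples the modified operator is a lift of $P$. Gronwall's inequality gives \eqref{eq:stable}.

Finally take $w\equiv1$, for which $Pw=(r-1)w$. For the degree of a point, take the indicator $w$ of its star, for which $\|Pw-w\|_2=O(1)$.
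\end{proof}

\section{Proof}\label{sec:proof}

We run the process in continuous time, with
\[ p=e^{-t},\qquad d=Dp^{r-1},\qquad\delta=d^{-1/(r-1)}. \]
Let $U=U(t)$ be the set of unsaturated vertices. Each edge of $\mc H[U]$ is selected at rate $1/d$. Let $t_\eps$ be the time at which $d=D^\eps$, and let $\delta_\eps=\delta(t_\eps)$. For any $U\subseteq V$ let $\Phi(U)$ be the expected value of $Y_w$ when the algorithm is run on $\mc H[U]$. For $S\subseteq U$ and $k\ge0$ define
\[ \phi_S(U)=\sum_{S'\subseteq S}(-1)^{|S'|}\Phi(U\setminus S'),\qquad I_k(U)=\sum_{S\subseteq U,\ |S|=k}\phi_S(U)^2. \]

We first show that the degrees and the stability condition persist until time $t_\eps$. We then study the last phase, from $t_\eps$ to termination. It contributes a nearly Gaussian term of variance $\sigma^2$. Moreover $I_k(U(t_\eps))$ is at most about $\mu D^{C\eps}$, with $C$ \emph{independent of $k$}. This uniformity lets us close a system of differential inequalities for the $I_k$, which shows that $\E I_1$ decays exponentially as we go back in time. It follows that the early choices contribute almost no variance.

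Throughout, $C$ denotes constants that depend only on $r$. We take $L$ large in terms of $r$, and $\eps$ small in terms of $r,c,L$. The notation $\tO$ hides a fixed power of $\log N$, which may depend on all fixed parameters. An event holds \emph{w.v.h.p.}\ if it fails with probability $N^{-\omega(1)}$. Our random variables on $\mc H$ are polynomially bounded, so such failures can be ignored in expectations. For the same reason, an estimate that holds w.v.h.p.\ at each fixed time can be integrated over time.

\subsection{Vertex degrees}

Let $d_v$ be the degree of $v$ in $\mc H[U]$. Let $B$ be the matrix of pair degrees of $\mc H[U]$ divided by $d$, with zero diagonal. For a matrix $X$ on $V$, let $\overline X$ be $p^{-1}$ times its restriction to $U$. Put
\[ R_s=e^{-sP}-I,\qquad Q_s=Pe^{-sP},\qquad K_s=I+\overline{R_s}. \]

\begin{lemma}\label{lem:deg}
Fix $t\le t_\eps$. If $|S|\le4$ then $\Pr(S\subseteq U)=(1+\tO(\delta_\eps^{1/3}))p^{|S|}$. Moreover, w.v.h.p.:
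\begin{enumerate}
\item[(a)] $|d_v/d-1|\le\delta_\eps^{1/3}$ for all $v\in U$, and every $j$-set with $2\le j\le r$ has degree at most $d\delta^{j-1}$ in $\mc H[U]$;
\item[(b)] for $0\le s\le\log D$ we have $\|e^{-sB}\|_2=\tO(1)$, $\|e^{-sB}\|_\infty\le\delta_\eps^{-1/100}$ and $\|e^{-sB}-K_s\|_2=\tO(\delta_\eps^{1/5})$;
\item[(c)] $\sum_{v\in U}|w_v|=\tO(p\|w\|_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_v=d_v/d-1$ for $v\in U$. Fix $b\ge2$ with $N^{1/b}\le\delta_\eps^{-1/200}$. Let $T$ be the first time that $\|\xi\|_b>\delta_\eps^{1/3}$ or the second part of (a) fails. Until we have shown that $T>t_\eps$, statements about time $t$ refer to the event $T>t$.

\emph{Survival of small sets.} Let $|S|\le\log^3N$. While $S\subseteq U$, edges meeting $S$ are selected at total rate $|S|+\tO(\delta_\eps^{1/3})$. The indicator of $S\subseteq U$, multiplied by the exponential of the integral of the rate, is a martingale. Hence
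\begin{equation}\label{eq:surv}
\Pr(S\subseteq U,\ T>t)\le2p^{|S|}.
\end{equation}
The same martingale gives the first assertion once we know that $T>t_\eps$ w.v.h.p.

Let $m=\lceil\log^2N\rceil$. By \eqref{eq:surv}, the $m$th moment of the degree of a $j$-set is at most $2\big(\sum_{i\ge j}(rm)^{i-j}\Delta_ip^{r-i}\big)^m$. By \eqref{eq:codeg} we have $\Delta_ip^{r-i}\le D^{-c}d\delta^{i-1}$ for $2\le i<r$, and $\Delta_r=d\delta^{r-1}$. So w.v.h.p.\ all $j$-sets with $2\le j<r$ have degree at most $\frac12d\delta^{j-1}$.

Similarly, for fixed $a_v\ge0$, w.v.h.p.\ $\sum_{v\in U}a_v=\tO(p\sum_va_v+\max_va_v)$. This gives (c). By \eqref{eq:stable}, the entries of $Q_s$ and $R_s$ are $\tO(\Delta_2/D)=\tO(p\delta)$. So $\overline{Q_s}$ and $\overline{R_s}$ have entries $\tO(\delta)$, and w.v.h.p.\ their absolute row sums are $\tO(1)$.

\emph{Stability.} Let $E_s=K_sB-\overline{Q_s}$, which vanishes at $t=0$. We claim that w.v.h.p.
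\begin{equation}\label{eq:E}
\|E_s\|_2\le\delta_\eps^{1/5}.
\end{equation}
Expand $E_s=B+\overline{R_s}B-\overline{Q_s}$. Discard the diagonal of $\overline{Q_s}$, and those terms of $(\overline{R_s}B)(u,z)$ that come from edges containing $u$. The discarded part has norm $\tO(\delta)$. What remains is a sum of terms
\[ c_\alpha\,p^{1-|S_\alpha|}\,\one[S_\alpha\subseteq U]\quad\text{in position }(u_\alpha,z_\alpha), \]
where $c_\alpha$ is constant, $|S_\alpha|\le r+1$, and $u_\alpha,z_\alpha$ are distinct elements of $S_\alpha$. If all terms are taken in absolute value, the row and column sums are $\tO(1)$. For $v\ne u$, the terms with $v\in S_\alpha$ contribute $\tO(\delta)$ to row $u$ and to column $u$. The Hermitian and skew-Hermitian parts have the same properties, so it suffices to treat a Hermitian matrix $F$ of this form.

For an edge $h\subseteq U$, let $X_h$ be the sum of the terms for which $h$ meets $S_\alpha\setminus\{z_\alpha\}$. The rows of $F-X_h$ indexed by $h$ vanish. So, for fixed $m$, selecting $h$ changes $\tr F^{2m}$ to $\tr(F-X_h)^{2m}$. In absolute value $X_h$ has column sums $\tO(\delta)$ and row sums $\tO(1)$. Bounding norms by such sums gives $\|X_h\|_2=\tO(\delta^{1/2})$ and
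\[ \Big\|\frac1d\sum_hX_hX_h^*\Big\|_2=\tO(\delta),\quad \Big\|\frac1d\sum_hX_h^*X_h\Big\|_2=\tO(1),\quad \Big\|\partial_tF-\frac1d\sum_hX_h\Big\|_2=\tO(\delta_\eps^{1/3}). \]
The last estimate holds because both expressions multiply term $\alpha$ by $|S_\alpha|-1+O(\delta_\eps^{1/3})$.

For $j\ge2$ consider the multilinear form $\frac1d\sum_h\tr(X_hZ_1\cdots X_hZ_j)$. By Cauchy--Schwarz it is at most $\tO(\delta^{(j-1)/2})$ times the trace norm of any one $Z_i$ times the operator norms of the others. Multilinear interpolation of Schatten norms, as in \cite{BvH}, therefore bounds it by $\tO(\delta^{(j-1)/2})\tr|F|^{2m-j}$ when the $Z_i$ are powers of $F$ of total degree $2m-j$. Hence the drift of $\tr F^{2m}$ is at most
\[ \sum_{j=1}^{2m}\tO(\delta_\eps^{j/4})\tr|F|^{2m-j}\le\frac{\tr F^{2m}}{\log D}+\tO(N\delta_\eps^{m/2}). \]
Since $t\le\log D$, we get $\E[\tr F^{2m};T>t]=\tO(N\delta_\eps^{m/2})$. As $m$ is arbitrary, \eqref{eq:E} follows, simultaneously for all $s$ by passing to a fine grid.

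Interpolating with $\|E_s\|_\infty=\tO(1)$ gives $\|E_s\|_b=\tO(\delta_\eps^{2/(5b)})$. Since $\partial_sK_s=-K_sB+E_s$, we have
\[ e^{-sB}=K_s-\int_0^sE_{s'}e^{-(s-s')B}\,ds'. \]
Gronwall's inequality in $\ell^2$ and in $\ell^b$ now gives (b).

\emph{Degrees.} While $v$ survives, $d_v$ decreases at rate $\sum_uB(v,u)d_u+O(d\delta)$. So the drift of $\xi_v$ is $-(B\xi)_v+O(\delta)$. Fix $t'\le t_\eps$ and consider $(K_{t'-t}\xi)_v$, frozen just before $v$ is saturated. It starts at $0$, and it equals $\xi_v(t')$ at time $t'$ if $v$ survives. The drift of $\one[u\in U]\xi_u/p$ is $\big(-(B\xi)_u-\xi_u^2+O(\delta)\big)/p$ for $u\in U$. So the drift of our variable is
\[ -(E_{t'-t}\xi)_v+\tO(\delta_\eps^{2/3}). \]
One selection changes $\xi_v$ by $O(\delta)$ and changes $\xi$ by $O(1)$ in $\ell^1$. The jumps are therefore $\tO(\delta)$, and their absolute values accumulate at rate $\tO(1)$. By Freedman's inequality \cite{Fr}, the martingale part is w.v.h.p.\ $\tO(\delta_\eps^{1/2})$. Thus
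\[ \|\xi(t')\|_b\le\tO\big(N^{1/b}\delta_\eps^{1/2}+\delta_\eps^{2/(5b)}\delta_\eps^{1/3}\big)\le\tfrac12\delta_\eps^{1/3}. \]

We have improved both bounds defining $T$ by a factor $2$ at any fixed time. Apply this on a grid of spacing $(ND)^{-2}$. W.v.h.p.\ there are at most $\log N$ selections between consecutive grid points, which is too few to violate either bound. So $T>t_\eps$ w.v.h.p.
\end{proof}

\subsection{Short cycles}

A \emph{walk} of length $\ell\ge1$ is a sequence $v_0e_1v_1\dots e_\ell v_\ell$ in which $v_{i-1},v_i$ are distinct vertices of $e_i$ and $e_i\ne e_{i+1}$. Trees and cycles refer to the incidence graph. Call $x\in U$ \emph{cyclic} if it starts a closed walk in $\mc H[U]$ of length at most $6L$.

\begin{lemma}\label{lem:walk}
At time $t_\eps$, a given vertex is cyclic with probability $O(pD^{-c/2})$. W.v.h.p.\ any two vertices, equal or not, are joined in $\mc H[U]$ by $\tO(1)$ walks of length at most $6L$.
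\end{lemma}

\begin{proof}
Let $\Gamma$ be the hypergraph formed by the edges of such a walk, and let $X\subsetneq V(\Gamma)$ contain its ends. Every edge has two vertices that lie in $X$ or in another edge. Fix the image of $X$. We claim that the number of extensions to a copy of $\Gamma$ in $\mc H$, multiplied by $p^{|V(\Gamma)\setminus X|}$, is $O(D^{-c/2})$.

Embed the edges one at a time, skipping any whose vertices are all placed. An edge with $j$ placed vertices contributes $O(\Delta_jp^{r-j})$. This is $O(d)$ if $j=1$ and $O(dD^{-c})$ if $2\le j<r$. Give preference to edges of the second kind. If none ever occurs, consider the last edge embedded. Any other edge containing one of its $r-1$ new vertices would contain them all, which is impossible as $\Delta_{r-1}=1$. So those vertices lie neither in $X$ nor in another edge, a contradiction. The product is thus $O(d^{6L}D^{-c})$, which proves the claim.

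The first assertion follows from \eqref{eq:surv}. For the second, expand the $m$th moment of the number of copies with given ends, where $m=\lceil\log^2N\rceil$. Each successive copy can overlap the previous ones in $\tO(1)$ ways, and by the claim each way contributes at most $1$. The moment is therefore at most $2\,\tO(1)^m$.
\end{proof}

\subsection{The covering tree}

In this subsection and the next two, $p,d,\delta,U$ take their values at time $t_\eps$. We fix $G=\mc H[U]$ satisfying the w.v.h.p.\ conclusions of Lemmas~\ref{lem:deg} and \ref{lem:walk}. To finish the process, give the edges independent uniform \emph{arrival times} $\theta_e\in[0,1]$ and consider them in order. Put
\[ \rho(\theta)=(1+(r-1)d\theta)^{-1/(r-1)},\qquad s=-\log\rho(\theta),\qquad s_*=-\log\rho(1), \]
so that $ds=d\rho^{r-1}\,d\theta$ and $\rho(1)=\Theta(\delta)$.

Let $\widetilde G$ be the universal cover of $G$, that is, the tree of walks from a vertex. It carries its own independent arrival times, and its vertices inherit the weights $w$. The process on $\widetilde G$ is well defined because a given walk of length $\ell$ has monotone times with probability at most $2/\ell!$. For the same reason, the differences and covariances below converge absolutely when summed vertex by vertex.

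On $\widetilde G$, let $q_v(\theta)$ be the probability that $v$ is unsaturated at time $\theta$. Let $a_v(\theta)$ be the change in the expectation of $Y_w$ caused by conditioning on this event. A subscript $ve$ denotes the same quantity in the component of $v$ after deleting the edge $e\ni v$. Call $e$ \emph{available to $v$} if each $u\in e\setminus v$ is unsaturated at time $\theta_e$ in its own component after deleting $e$. Then $v$ is saturated by the first edge available to it. Therefore
\begin{equation}\label{eq:cavity}
q_v=\prod_{e\ni v}m_{ev},\qquad q_{ve}=\frac{q_v}{m_{ev}},\qquad m_{ev}(\theta)=1-\int_0^\theta\prod_{u\in e\setminus v}q_{ue}.
\end{equation}

\begin{lemma}\label{lem:tree}
Uniformly in $v,e,\theta$, we have $q_v=(1+O(\delta^{1/4}))\rho$ and $m_{ev}=1-O(d^{-1}\log d)$. Moreover
\[ a_v(1)=\frac{w_v}2+\frac12\int_0^{s_*}e^{-s}(e^{-2sB}w)_v\,ds+O(\delta^{1/5}). \]
\end{lemma}

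\begin{proof}
Let $y_v=\log(q_v/\rho)$. As long as $\|y\|_\infty\le\delta^{1/4}$ and every $m_{ev}\ge1/2$, \eqref{eq:cavity} gives the stated bound on $m_{ev}$. It also gives
\[ \frac{dy_v}{ds}=1-\frac{1+\tO(1/d)}d\sum_{e\ni v}\exp\Big(\sum_{u\in e\setminus v}y_u\Big)=-(By)_v+O(\delta^{1/3}). \]
By Lemma~\ref{lem:deg}(b), $\|y\|_\infty=\tO(\delta^{1/3-1/100})$. So the assumed bounds persist up to $\theta=1$.

Let $\psi_v(\theta)$ be the expected difference between $Y_w$ and its value with $v$ deleted, given that $v$ is unsaturated at time $\theta$. If $v$ is never saturated, the difference is $w_v$. If $v$ is saturated by $e$, the effect is to delete the other vertices of $e$ from their components. Hence
\[ q_v(\theta)\psi_v(\theta)=q_v(1)w_v-\sum_{e\ni v}\int_\theta^1q_{ve}\Big(\prod_{u\in e\setminus v}q_{ue}\Big)\sum_{u\in e\setminus v}\psi_{ue}. \]
Conditioning on the survival of $v$ until $\theta$ conditions each of its branches, independently, not to be available before $\theta$. Hence
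\[ a_v(\theta)=\psi_v(\theta)-\psi_v(0)-\sum_{e\ni v}\frac1{m_{ev}(\theta)}\int_0^\theta\Big(\prod_{u\in e\setminus v}q_{ue}\Big)\sum_{u\in e\setminus v}a_{ue}. \]
The same equations hold for $\psi_{vf}$ and $a_{vf}$ with the edge $f$ omitted.

Use $s$ as the variable and put $\chi=e^{s_*-s}\psi$. The equations become
\[ \chi(s)=w-\int_s^{s_*}B\chi,\qquad a(s)=\psi(s)-\psi(0)-\int_0^sBa, \]
up to errors $\tO(\delta^{1/4}(1+\sup|\chi|+\sup|a|))$, where the first equation does not involve $a$. The suprema include the doubly subscripted quantities, which agree with the others to within the same errors. By Lemma~\ref{lem:deg}(b), solving either equation multiplies the supremum norm of its input by $\tO(\delta^{-1/100})$. Thus $\psi(s)=e^{-(s_*-s)(I+B)}w+\tO(\delta^{0.23})$, and then
\[ a(s_*)=\int_0^{s_*}(I+B)e^{-s(I+2B)}w\,ds+O(\delta^{1/5}). \]
Writing $I+B=\frac12(I+2B)+\frac12I$ completes the proof.
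\end{proof}

\subsection{Chains of dependence}

To decide whether all vertices of a set $X$ are unsaturated just before time $\theta$, we use the following \emph{query} $(X,\theta)$. Read the times of all edges meeting $X$, other than the edge that called the query. Go through the pairs $v\in X$, $f\ni v$ with $\theta_f<\theta$ in increasing order of time, letting $f$ call the query $(f\setminus v,\theta_f)$. Answer ``no'' as soon as a call answers ``yes'', and answer ``yes'' if none does. The answer is correct by induction on $\theta$. The fate of $x$ is given by the query $(\{x\},1)$.

We need a way to count the chains that occur in queries, in either $G$ or $\widetilde G$. A \emph{route} from a vertex set $W$ is a sequence of edges $e_1,\dots,e_\ell$ such that $e_1\not\subseteq W$, only $e_1$ meets $W$, and two of the edges meet exactly when they are consecutive. The \emph{new} vertices of $e_i$ are those outside $W\cup e_{i-1}$, and $n_i\in[1,r-1]$ is their number. The route \emph{leads to} each new vertex of $e_\ell$. Any sequence of successively intersecting edges that joins $W$ to $u\notin W$ has a subsequence that is a route leading to $u$.

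A \emph{move} is a route labelled increasing or decreasing, and also full or weak. The \emph{weight} of a full move is
\[ \int\prod_{i=1}^\ell(2\rho(\theta_i))^{n_i}\,d\theta_1\cdots d\theta_\ell, \]
taken over sequences in $[0,1]$ that are monotone in the stated direction. The weight of a weak move is the same integral with its earliest edge left out. In particular, a single edge is a weak move of weight $1$.

A \emph{figure} rooted at $x$ is built from $W=\{x\}$ by a bounded number of moves. Each move starts from the current $W$ and adds its vertices to $W$. The weight of a figure is the product of the weights of its moves.

\begin{lemma}\label{lem:count}
Let $|W|=\tO(1)$.
\begin{enumerate}
\item[(i)] The figures with $j$ moves and a given root have total weight $\tO(d^{Cj})$. Those with more than $\log^2N$ edges have total weight $N^{-\omega(1)}$.
\item[(ii)] In $G$, let $\omega_W(u)$ be the total weight of full moves from $W$ leading to $u$, with $\omega_W(u)=1$ for $u\in W$. Then $\|\omega_W\|_2=\tO(1)$.
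\item[(iii)] In $\widetilde G$, let $i\le3L$. The moves of length at least $i$ from a given vertex that lead to a lift of a given vertex of $G$ have total weight $\tO(d^{C-i})$.
\item[(iv)] A \emph{closing figure} in $G$ is a figure with at most ten moves whose edges form a tree, together with one more edge that meets this tree at least twice. The closing figures rooted at $x$ that contain no closed walk from $x$ of length at most $6L$ have total weight $\tO(d^{C-L})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $e_{i-1}$, there are at most $Cd$ choices for $e_i$. By Lemma~\ref{lem:walk}, only $\tO(1)$ of them have $n_i<r-1$. Also $\int_0^1d\rho^{r-1}=s_*$ and $\int_0^1\rho=O(\delta)$. So the full moves of length $\ell$ from $W$ have total weight at most $C|W|^2(C\log d)^\ell/\ell!$. For weak moves we replace $\ell$ by $\ell-1$ and multiply by $Cd$. Summing over $\ell$ gives (i).

In (ii), the moves of length at most $L$ have total weight $\tO(1)$. For a longer move leading to $u$, the last $L$ edges have $\tO(1)$ choices given the earlier ones, and each contributes $O(\delta)$. So the longer moves contribute a vector with $\ell^1$ norm $\tO(d^C)$ and $\ell^\infty$ norm $\tO(d^C\delta^L)$. This proves (ii). The same argument proves (iii), since on the tree each edge contributes $O(d^{-1}\log d)$.

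In (iv), a closing figure whose tree has $m$ edges has weight at most $d^{10}(C\log d/d)^m/m!$. It contains a path from $x$ followed by a cycle. If the cycle has more than $L$ edges, its last $L$ edges join two vertices of earlier edges. Otherwise the path has more than $L$ edges, and its last $L$ edges together with the cycle form a closed walk of length at most $3L+1$. In both cases Lemma~\ref{lem:walk} leaves $\tO(1)$ choices for a group of at least $L$ edges. So there are $\tO(1)C^md^{m+1-L}$ such figures, and we sum over $m$.
\end{proof}

A \emph{$W$-variant} of the process is obtained by deleting some vertices of $W$ and changing the times of some edges contained in $W$.

\begin{lemma}\label{lem:joint}
Let $W_0\subseteq W$, where $W\subseteq U$ has at most $\log^3N$ vertices, and let $\vartheta_u\in[0,1]$ for $u\in W_0$. Condition on the times of the edges contained in $W$. The probability that each $u\in W_0$ is present and unsaturated before $\vartheta_u$ in some $W$-variant is at most $\prod_{u\in W_0}2\rho(\vartheta_u)$. The same holds in $\widetilde G$ when $W$ is the vertex set of a figure.
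\end{lemma}

In Lemma~\ref{lem:joint} the variant may depend on $u$. Before proving it we explain its use. A full move is \emph{realized} if its times are monotone in the stated direction, and the new vertices of each edge are unsaturated before the time of that edge in some variant. A weak move is realized if the same holds with the time of the edge's earlier neighbour on the route, nothing being required of the earliest edge. By the lemma,
\begin{equation}\label{eq:real}
\Pr(\text{all moves of a given figure are realized})\le\text{its weight}.
\end{equation}
In $G$ we use this only for figures with $O(\log^2N)$ edges. Applying it to initial parts of longer figures shows, by Lemma~\ref{lem:count}(i), that w.v.h.p.\ none of those is realized.

Two sources of realized moves will be used. First, if $e$ calls a query in which $f$ makes a call, then the vertices under examination are unsaturated before $\theta_f$. So any route extracted from a chain of nested calls, in either direction, is a realized weak move.

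Second, suppose that deleting a vertex $u\ne x$, or changing the time of an edge $e$, changes the fate of $x$. An edge other than $e$ that avoids $u$ and is selected in only one of the two runs meets an earlier edge selected only in the other run. So $x$ is joined to $u$, or to $e$, by a chain of selected edges with decreasing times. Any route extracted from this chain that avoids the altered edges is a realized full move.

\begin{proof}[Proof of Lemma~\ref{lem:joint}]
In $\widetilde G$, each $u\in W_0$ lies in $O(1)$ edges of the figure. None of its other edges can be available before $\vartheta_u$. These events are independent, so \eqref{eq:cavity} and Lemma~\ref{lem:tree} give the result. In particular \eqref{eq:real} holds in $\widetilde G$.

In $G$, call a pair $u\in W_0$, $e\ni u$ \emph{clean} if no walk of length at most $6L$ begins with $u,e$ and ends in $W$. By Lemma~\ref{lem:walk}, each $u$ is in only $\tO(1)$ pairs that are not clean. Suppose that a walk of length at most $3L$ from a clean pair ends with the edge $f$. Then it is the only walk of length at most $3L$ from $W$ that ends with $f$ and has no interior vertex in $W$. Otherwise we could join the two walks, cancel their common end, and contradict cleanness.

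Take the clean pairs one at a time, read $\theta_e$, and run the query $(e\setminus u,\theta_e)$ in the unaltered $G$. The \emph{depth} of an edge is the length of the walk from $u$ by which it is read. By \eqref{eq:real}, the corresponding query in $\widetilde G$ reads at most $d^{C_1}$ edges in expectation, where $C_1=C_1(r)$. Abandon the query just before it would
\begin{enumerate}
\item[(1)] read more than $d^{C_1+3}$ edges;
\item[(2)] read, at depth greater than $L$, an edge within distance $L$ of $W$;
\item[(3)] read an edge that an earlier query has read; or
\item[(4)] read an edge for the second time.
\end{enumerate}
Given the history, we can couple the query until it is abandoned with a fresh query in $\widetilde G$.

Event (1) has probability at most $d^{-3}$. By the uniqueness just proved, (2) can occur only at depth greater than $3L$. So by Lemma~\ref{lem:count}(iii) it has probability $\tO(d^Ld^{C-3L})$. Uniqueness and rule (2) for earlier queries show that (3) can occur only at depth greater than $L$. It therefore has probability $\tO(d^{C_1+4}d^{C-L})$. If (4) is the first to occur, then following two chains of calls until their projections first close a cycle gives a closing figure whose tree is realized in $\widetilde G$. Here $u$ lies only in the clean edge $e$, so Lemma~\ref{lem:count}(iv) bounds the probability by $\tO(d^{C-L})$. For large $L$, the query is abandoned with conditional probability at most $d^{-2}$.

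A completed query reads no edge meeting $W$ except $e$, so its answer is the same in every variant containing $u$. If the answer is ``yes'' and $\theta_e<\vartheta_u$, then $u$ is saturated before $\vartheta_u$ in all those variants. This has conditional probability at least $1-m_{eu}(\vartheta_u)-d^{-2}$. The probability in the lemma is therefore at most
\[ \prod_{(u,e)\text{ clean}}\big(m_{eu}(\vartheta_u)+d^{-2}\big)\le\prod_{u\in W_0}(1+o(1))q_u(\vartheta_u).\qedhere \]
\end{proof}

\subsection{The last phase}

Put $\nu=p\|w\|_1$, so that $\nu=\Theta(\mu/\delta)$.

\begin{lemma}\label{lem:smooth}
For every fixed $k\ge1$ we have $I_k(U)=\tO(\nu d^C)$, where $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
Use the same arrival times for all $2^k$ terms of $\phi_S$, where $S=\{u_1,\dots,u_k\}$. A vertex $x$ contributes nothing unless, for each $i$, deleting $u_i$ changes its fate in some $S$-variant. In that case every $u_i\ne x$ is joined to $x$ by a chain of selected edges.

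We expand $\phi_S^2$ using two independent sets of times and vertices $x,x'$, and sum over $S$. In the first copy, build a figure from $x$ by a full move to $u_1$. In the second, build one from $u_1$ by a full move to $x'$. Moves to vertices already present are omitted. By Lemmas~\ref{lem:deg}(c) and \ref{lem:count}(i), the sum of $|w_x|$ times the two weights, over $x,u_1,x'$, is $\tO(\nu d^C)$.

For $i=2,\dots,k$, extend both figures by full moves to $u_i$. If their current vertex sets are $W$ and $W'$, summing over $u_i$ and the two moves costs
\[ \sum_u\omega_W(u)\omega_{W'}(u)=\tO(1), \]
by Lemma~\ref{lem:count}(ii). Both final figures contain $S$, so \eqref{eq:real} applies to each.
\end{proof}

\begin{lemma}\label{lem:var}
Averaging over $U=U(t_\eps)$, we have $\E|\Var(Y_w\mid U)-\sigma^2|=O(\delta^{1/7}\mu)$.
\end{lemma}

\begin{proof}
Fix $G$, and let $Z_x$ indicate that $x$ is never saturated. Consider the queries for $x$ and $y$, first with the same times and then with independent times. An outcome in which they read disjoint sets of edges has the same probability in both experiments. So $\Cov(Z_x,Z_y)$ is the difference, between the two experiments, of the probability that both queries answer ``yes'' and read a common edge. The same is true in $\widetilde G$.

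Outcomes in $G$ in which the edges read form a tree correspond, with equal probabilities, to outcomes in $\widetilde G$ in which the edges read project injectively. In every other outcome, four walks of calls and reads already project onto a subgraph with a cycle. Two of them lead from $x$ and $y$ to a common edge, and two lead to a coincidence. Follow these walks from $x$ until a cycle first closes. This gives a closing figure whose tree is realized, and at most three further moves reach $y$.

By \eqref{eq:real} and Lemma~\ref{lem:count}, the total probability of the other outcomes, summed over $y$, is $\tO(d^{C-L})$ if $x$ is not cyclic and $\tO(d^C)$ in any case. On the tree, $\Cov(Z_x,Y_w)=q_x(1)a_x(1)$. Thus, by Lemma~\ref{lem:walk},
\[ \E\Big|\Var(Y_w\mid U)-\sum_{x\in U}w_xq_x(1)a_x(1)\Big|=\tO\big(\nu d^C(d^{-L}+D^{-c/2})\big). \]

It remains to evaluate the sum by Lemma~\ref{lem:tree}. By Lemma~\ref{lem:deg}(b),(c), the quadratic form $\langle w,e^{-sB}w\rangle$ on $U$ is within $\tO(\delta^{1/5}\nu)$ of
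\[ \sum_{x\in U}w_x^2+\frac1p\sum_{x,y\in U}w_xR_s(x,y)w_y. \]
The first assertion of Lemma~\ref{lem:deg}, together with the entry bound $R_s=\tO(p\delta)$, shows that this expression has mean $p\langle w,e^{-sP}w\rangle+\tO(\delta^{1/3}\nu)$ and variance $\tO(\delta^{1/3}\nu^2+\nu)$. Finally, $p\rho(1)=(1+O(1/d))p_*$ and
\[ \frac12I+\frac12\int_0^{s_*}e^{-s(I+2P)}\,ds=(I+P)(I+2P)^{-1}+\tO(\delta).\qedhere \]
\end{proof}

\begin{lemma}\label{lem:clt}
Given $G$, if $\Var(Y_w\mid U)\ge\sigma^2/2$, then the standardized law of $Y_w$ is within $\tO((d^C/\mu)^{1/5})$ of $\mc N(0,1)$ in Kolmogorov distance.
\end{lemma}

\begin{proof}
Number the edges of $G$, and let $\nabla_j$ be the difference operator that resamples $\theta_j$. If $x$ contributes to $\nabla_i\nabla_jY_w$, then it is joined to both edges $i$ and $j$ by chains of selected edges. Cut these chains at the two resampled edges, and treat those edges as weak moves. Then a bounded number of realized moves leads from any one of $x,i,j$ to the other two. By \eqref{eq:real} and Lemma~\ref{lem:count}(i), for each fixed $m$,
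\[ \E|\nabla_jY_w|^m=\tO(d^{Cm}),\qquad \sum_i\E\Big(|\nabla_iY_w|+\sum_{j\ne i}|\nabla_i\nabla_jY_w|\Big)^2=\tO(\nu d^C). \]
For the second bound, root the figure at the first vertex $x$ in the expansion and use Lemma~\ref{lem:deg}(c).

Let $M_j=\E[\nabla_jY_w\mid\theta_1,\dots,\theta_j]$ be the martingale differences of $Y_w$. The first bound shows that w.v.h.p.\ $\max_j|M_j|\le d^C$. So $\sum_j\E M_j^4=O(d^C\Var(Y_w\mid U))$.

Resampling $\theta_i$ leaves $M_j$ unchanged for $j<i$. It changes $M_i$ by a conditional expectation of $\nabla_iY_w$, and $M_j$ for $j>i$ by a conditional expectation of $\nabla_i\nabla_jY_w$. The dual form of Doob's inequality states that $\|\sum_j\E[A_j\mid\mc F_j]\|_{L^2}\le2\|\sum_jA_j\|_{L^2}$ for $A_j\ge0$ and any filtration. With the Efron--Stein inequality it gives $\Var(\sum_jM_j^2)=\tO(\nu d^C)$.

The theorem of Heyde and Brown \cite{HB} bounds the Kolmogorov distance by a constant times
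\[ \bigg(\frac{\sum_j\E M_j^4+\Var(\sum_jM_j^2)}{(\sum_j\E M_j^2)^2}\bigg)^{1/5}, \]
and the lemma follows.
\end{proof}

\subsection{Decay of early variations}

We now let $t$ vary again.

\begin{lemma}\label{lem:early}
For $t\le t_\eps$ we have $\Var\Phi(U(t))=\tO\big(1+\mu D^{C\eps}e^{-(t_\eps-t)/2}\big)$.
\end{lemma}

\begin{proof}
Here constants may depend on the orders of the differences involved, which are bounded. For an edge $h\subseteq U$ disjoint from $S$, put
\[ g(S,h)=\phi_S(U)-\phi_S(U\setminus h),\qquad g_j(S,h)=\sum_{J\subseteq h,\ |J|=j}\phi_{S\cup J}(U). \]
By inclusion--exclusion, $g=\sum_{j=1}^r(-1)^{j+1}g_j$. Let $\langle\cdot,\cdot\rangle_k$ denote $1/d$ times the sum of a product over disjoint pairs $(S,h)$ with $|S|=k$, and let $H_k=\langle g,g\rangle_k$. Terms with a negative index are zero.

The definition of the process gives $\sum_{h\subseteq U}(\Phi(U)-\Phi(U\setminus h))=0$ for every $U$. Taking the alternating sum of this identity over the sets $U\setminus S'$, $S'\subseteq S$, yields
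\begin{equation}\label{eq:harm}
\sum_{h\subseteq U}g(S\setminus h,h)=0.
\end{equation}
Selecting an edge $h$ disjoint from $S$ changes $\phi_S^2$ by $g(S,h)^2-2\phi_Sg(S,h)$. Selecting an edge that meets $S$ removes the term $\phi_S^2$ from $I_k$. We use \eqref{eq:harm} to rewrite the cross terms as a sum over edges that meet $S$. When Lemma~\ref{lem:deg}(a) holds, the drift of $I_k$ is therefore
\begin{equation}\label{eq:drift}
H_k-(k+o(1))I_k+2\sum_{j=1}^r\langle g,g_j\rangle_{k-j}.
\end{equation}
Lemma~\ref{lem:deg}(a) and Cauchy--Schwarz also give
\begin{equation}\label{eq:gj}
\langle g_j,g_j\rangle_k=O(\delta^{j-1}I_{k+j}).
\end{equation}
For fixed $S$, the sum $\frac1d\sum_hg_1(S,h)^2$ is the quadratic form of $I+B$ at the vector $(\phi_{S\cup v})_{v\in U\setminus S}$, up to a matrix of norm $o(1)$. By Lemma~\ref{lem:deg}(b) with $s=\log D$, the eigenvalues of $B$ are at least $-o(1)$. Hence
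\begin{equation}\label{eq:gap}
\langle g_1,g_1\rangle_{k-1}\ge(k-o(1))I_k.
\end{equation}
We use \eqref{eq:drift} twice. In each case the exceptional event of Lemma~\ref{lem:deg} contributes $N^{-\omega(1)}$ to expectations.

\emph{A rough bound for all orders.} Fix $K$, and fix $\eta>0$ with $e^{\eta t_\eps}\le\delta_\eps^{-1/4}$. Let $\lambda=\lambda_0e^{-(1+\eta)(t_\eps-t)}$, where $\lambda_0>0$ is a small constant. By \eqref{eq:drift} and \eqref{eq:gj}, the drift of $\sum_{k=0}^K\lambda^kI_k$ is at least
\[ H_0+\sum_{k=1}^K\lambda^k\Big(\frac{\eta k}2I_k+H_k-O(1)\sum_{j\ge1}\sqrt{I_kH_{k-j}}\Big). \]
Since $\lambda^k\sqrt{I_kH_{k-j}}\le\lambda^{j/2}(\lambda^kI_k+\lambda^{k-j}H_{k-j})$, this is nonnegative if $\lambda_0$ is small enough. At time $t_\eps$ the sum has expectation at most $N^3$, by Lemma~\ref{lem:smooth}. As $e^{t_\eps-t}=\delta_\eps/\delta$, we conclude that for each fixed $k$,
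\begin{equation}\label{eq:rough}
\E I_k=O\big(N^3(\delta_\eps^{3/4}/\delta)^k\big).
\end{equation}

\emph{Decay.} Now let $\lambda=\delta\delta_\eps^{-1/2}$ and $J_k=\lambda^{k-1}I_k$. Note that $d\lambda/dt=\lambda$, and that $\lambda$ and $\delta/\lambda$ are both at most $\delta_\eps^{1/2}$. By \eqref{eq:rough}, we can fix $K\ge r$ so that $\E J_k\le1$ for $K<k<K+r$ and all $t\le t_\eps$.

In \eqref{eq:drift}, drop $H_k$ and expand $g$ in terms of the $g_i$. Use \eqref{eq:gap} for the term $i=j=1$ and \eqref{eq:gj} for the others. The drift of $J_k$ is then at least
\[ (2k-1-o(1))J_k-O(1)\sum_{(i,j)\ne(1,1)}(\delta/\lambda)^{(i-1)/2}(\delta\lambda)^{(j-1)/2}\sqrt{J_kJ_{k+i-j}}, \]
where $1\le i\le r$ and $1\le j\le\min(k,r)$. Every coefficient in the sum is $o(1)$. So $\Psi(t)=\sum_{k=1}^K\E J_k$ satisfies $\Psi'\ge\Psi/2-1$. With Lemma~\ref{lem:smooth} this gives
\[ \Psi(t)\le2+e^{-(t_\eps-t)/2}\Psi(t_\eps)=\tO\big(1+\mu D^{C\eps}e^{-(t_\eps-t)/2}\big). \]
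Finally, $\Phi(U(t))$ is a martingale whose variance grows at rate $\E H_0$. By \eqref{eq:gj}, $H_0=O(\sum_{j\le r}\delta^{j-1}I_j)=O(\sum_{j\le r}J_j)$. Integrating from $0$ to $t$ proves the lemma.
\end{proof}

\subsection{Completing the proof}

Fix $\eps$ small enough for Lemmas~\ref{lem:var} and \ref{lem:clt}, with $C\eps<c/2$. Then fix $\eps'$ much smaller than $\eps$. We have $e^{-(t_{\eps'}-t_\eps)/2}=D^{-(\eps-\eps')/(2r-2)}$. So Lemma~\ref{lem:early}, applied with $\eps'$ at time $t_\eps$, gives
\[ \Var\big(\E[Y_w\mid U(t_\eps)]\big)=O(D^{-3\kappa}\sigma^2) \]
for some $\kappa=\kappa(r,c)>0$. Decreasing $\kappa$ if necessary, Lemma~\ref{lem:var} gives
\[ \E\big|\Var(Y_w\mid U(t_\eps))-\sigma^2\big|=O(D^{-2\kappa}\sigma^2). \]
The law of total variance now gives the asserted formula for $\Var Y_w$.

Outside an event of probability $O(D^{-\kappa})$, the conditional mean of $Y_w$ is within $D^{-\kappa}\sigma$ of $\E Y_w$, and its conditional variance is within $D^{-\kappa}\sigma^2$ of $\sigma^2$. Apply Lemma~\ref{lem:clt} to the conditional law and average over $U(t_\eps)$. This proves Theorem~\ref{thm:main}.\qed

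\end{document}
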